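\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Bad}{Bad}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\eps}{\varepsilon}

\title[Finite presentation with a Kazhdan factor]{Finite presentation of non-cocompact lattices\\ with a Kazhdan factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice with dense projections in a product $G_1\times G_2$ of totally disconnected locally compact groups, and suppose that $G_1$ has Property~(T). We prove that $\Gamma$ is finitely presented if and only if $G_1$ and $G_2$ are compactly presented. The lattice need not be cocompact or linear. The proof uses Property~(T) to repair partial sections of covering spaces, and the Lov\'asz Local Lemma to glue them.
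\end{abstract}

\maketitle

Finiteness properties pass from a locally compact group to its cocompact lattices, but they can fail badly for other lattices. Thomas and Wortman \cite{TW} showed that on a regular right-angled building, a non-cocompact lattice with a strict fundamental domain is never finitely generated. They set this against the complexes studied in \cite{BS,DJ,Z}. There the automorphism group has Property~(T), so every lattice is finitely generated by Kazhdan's theorem \cite{K}.

Kazhdan also asked whether Property~(T) forces finite presentation. It does not: the lattice $\SL_3(\F_q[t])$ is a counterexample (Behr \cite{Be1}). Indeed, by a theorem of Gandini \cite{Ga}, a non-cocompact lattice on a locally finite contractible $n$--dimensional complex is never of type $FP_n$. We show that Kazhdan's question has a positive answer as soon as the ambient group has a second factor, about which almost nothing need be assumed.

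Throughout, topological groups are second countable, totally disconnected and locally compact. Our main result is:

\begin{theorem}\label{t:main}
Let $\Gamma$ be a lattice in $G_1\times G_2$ whose projections to $G_1$ and to $G_2$ are dense. Suppose that $G_1$ has Property~{\rm(T)}. Then $\Gamma$ is finitely presented if and only if $G_1$ and $G_2$ are compactly presented.
\end{theorem}

This decides finite presentability for every lattice in such a product, irreducible or not.

\begin{corollary}\label{c:all}
If $G_1$ has Property~{\rm(T)}, then a lattice in $G_1\times G_2$ is finitely presented if and only if the closures of its two projections are compactly presented.
\end{corollary}

In geometric terms we obtain the following. The complex $X_2$ may, for instance, be any regular right-angled building.

\begin{corollary}\label{c:complex}
For $i=1,2$, let $X_i$ be a simply connected, locally finite polyhedral complex and let $G_i$ be a closed cocompact subgroup of $\Aut(X_i)$. Suppose that $G_1$ has Property~{\rm(T)}. Then every lattice $\Gamma$ in $G_1\times G_2$ which acts cocompactly on each factor $X_i$ is finitely presented. If moreover $X_1$ is contractible of dimension $2$, $X_2$ is a tree and $\Gamma$ is not cocompact, then $\Gamma$ is not of type $FP_3$.
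\end{corollary}

There is also a consequence for lattices in a single group. Such a lattice may need infinitely many relations, but finitely many suffice once we may move them by commensurators.

\begin{corollary}\label{c:comm}
Let $G$ be compactly presented with Property~{\rm(T)}, and let $\Lambda$ be a lattice in $G$ with dense commensurator. Then there are $h_1,\dots,h_n$ in the commensurator such that the HNN extension
\[
\big\langle\, \Lambda,\ t_1,\dots,t_n \ \big|\ t_i\lambda t_i^{-1}=h_i\lambda h_i^{-1}\ \text{ for }\lambda\in\Lambda\cap h_i^{-1}\Lambda h_i \,\big\rangle
\]
is finitely presented. In particular $\Lambda$ is recursively presented, and such lattices fall into countably many isomorphism classes.
\end{corollary}

The earlier finite presentation theorems known to us for non-cocompact lattices in such products rely on algebraic structure. They use reduction theory for arithmetic groups (Behr \cite{Be2}, Bux--K\"ohl--Witzel \cite{BKW}) or root groups for twin buildings (Abramenko--M\"uhlherr \cite{AM}, Marchionna \cite{M}). For a general lattice neither tool is available, and we have no description of the cusps. We use only that they have small volume.

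The proof of Theorem~\ref{t:main} is in Section~\ref{s:proof}. It rests on the \emph{partial sections} studied in Section~\ref{s:sections}. Several ingredients have antecedents. The limiting argument in Lemma~\ref{l:energy} is modelled on Shalom's proof that Kazhdan groups are quotients of finitely presented Kazhdan groups \cite{Sh}. Kun and Thom \cite{KT} used Property~(T) to improve approximate symmetries so that they can be composed indefinitely, as we do in Lemma~\ref{l:identify}. Gaboriau and Tucker-Drob \cite{GT} combined a strongly ergodic action with a commuting ergodic one to prove non-approximability, a measured counterpart of finite generation. Theorem~\ref{t:main} lies one dimension above their result.

The following examples show the scope and the limits of Theorem~\ref{t:main}. In (1) and (2) the conclusion is known, and only the proof is new.
\begin{enumerate}
\item Let $\mathbf G$ be a simply connected, absolutely almost simple group over a global function field. Suppose that $\mathbf G$ is isotropic at two places of the finite set $S$, with rank at least $2$ at one of them. By strong approximation Theorem~\ref{t:main} applies, so $\mathbf G(\mathcal O_S)$ is finitely presented. This is part of Behr's theorem \cite{Be2}.
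\item A $2$--spherical Kac--Moody group over a large finite field is a lattice on the product of its two buildings (R\'emy \cite{R}), and the completed factors have Property~(T) \cite{DJ}. So Corollary~\ref{c:complex} gives finite presentation without the amalgam of \cite{AM}.
\item Corollary~\ref{c:comm} applies to $\SL_3(\F_q[t])$. It gives finitely presented non-cocompact lattices on the product of an $\widetilde A_2$--building and a tree, whose vertex stabilizers in the tree are not finitely presented.
\item The group $\SL_3(\F_q[t])$ shows that the second factor is needed. The group $\SL_2(\F_q[t,t^{-1}])$ is not finitely presented (Stuhler \cite{St}), so Property~(T) is needed as well. By (3) and \cite{Ga}, the conclusion cannot be raised to type $F_3$. We do not know whether it can be when both factors have Property~(T).
\end{enumerate}

\section{Graphs and densities}\label{s:graphs}

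This section fixes notation and records one consequence of Property~(T). Our references are \cite{CH} for compact presentation and \cite{BHV} for Property~(T).

Let $G$ be a noncompact, compactly generated group. Then $G$ has a \emph{Cayley--Abels graph} $X$. This is a connected, locally finite simplicial graph on which $G$ acts vertex-transitively, with compact open stabilizers. The group $G$ is compactly presented if and only if, for some $r$, attaching discs along all loops of length at most $r$ makes $X$ simply connected \cite[Corollary 8.A.9]{CH}. In that case, after joining all pairs of vertices at distance at most $r$, we may assume that it is enough to fill the triangles. We then call $X$ \emph{triangle-connected}.

Let $V$ be the vertex set of $X$, let $D$ be the valence, and fix $o\in V$ with stabilizer $U$. We write $B(v,r)$ for the ball of radius $r$ about $v$ and $b_r$ for its cardinality. For $A\subset V$, let $N_r(A)$ be its $r$--neighborhood and $X[A]$ the subgraph it spans. Let $P$ be the transition matrix of the lazy random walk, so that $P(v,v)=\frac12$ and $P(v,u)=\frac1{2D}$ if $u\sim v$.

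For the rest of this section and in Section~\ref{s:sections}, $G$ has Property~(T). The letter $C$ denotes constants which depend only on $G$ and $X$, and which may change from line to line.

A $U$--fixed vector $\zeta$ in a unitary representation $\pi$ of $G$ defines a map on $V$ by $\zeta(go)=\pi(g)\zeta$. Put $P\zeta=\sum_vP(o,v)\zeta(v)$. As $G$ is unimodular, $P$ is self-adjoint on $U$--fixed vectors, with $0\le P\le1$ and
\begin{equation}\label{e:dirichlet}
4\langle(1-P)\zeta,\zeta\rangle=\frac1D\sum_{u\sim o}\|\zeta(u)-\zeta(o)\|^2 .
\end{equation}
The set of $g$ with $go\in B(o,1)$ is compact and generates $G$, so it is a Kazhdan set. Hence there is $\kappa\in(0,1)$ such that $P\le1-\kappa$ whenever $\pi$ has no nonzero invariant vector.

By a \emph{lattice over $G$} we mean a group $\Lambda$ with a homomorphism to $G$ whose kernel is finite and whose image is a lattice. Such a group is finitely generated \cite{K}. For a bounded $\Lambda$--invariant function $f$ on $V$, put
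\[
\int f=\Big(\sum_{v\in\Lambda\backslash V}\frac1{|\Lambda_v|}\Big)^{-1}\sum_{v\in\Lambda\backslash V}\frac{f(v)}{|\Lambda_v|}=\int_{\Lambda\backslash G}f(go)\,dg,
\]
where $dg$ is the right-invariant probability measure. This number is unchanged if $\Lambda$ is replaced by a subgroup of finite index. So it is defined for all \emph{periodic} functions, meaning those invariant under some such subgroup. The \emph{density} of a periodic set $A$ is $d(A)=\int1_A$. Every orbit has positive density. Summing over orbits of pairs gives the mass transport identity
\[
\int\sum_uF(\cdot,u)=\int\sum_uF(u,\cdot)
\]
for nonnegative periodic $F$ on $V\times V$.

For $0<\eps\le1$, an \emph{$\eps$--weight} is a periodic function $w\colon V\to(0,1]$ with $w(u)\le(1+\eps)w(v)$ whenever $u\sim v$. We write $w(A)=\int w1_A$. By mass transport,
\begin{equation}\label{e:nbhd}
d(N_r(A))\le b_r\,d(A)\qquad\text{and}\qquad w(N_r(A))\le2^rb_r\,w(A).
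\end{equation}
Finally, put $|\nabla f|^2(v)=\frac1D\sum_{u\sim v}|f(u)-f(v)|^2$.

\begin{lemma}\label{l:poincare}
Let $w$ be an $\eps$--weight with $\eps^2\le\kappa/2$. If $f$ is a bounded periodic real function which vanishes outside a set of density at most $\frac12$, then
\[
\int wf^2\le\frac2\kappa\int w|\nabla f|^2 .
\]
\end{lemma}

\begin{proof}
Pass to a subgroup of $\Lambda$ preserving $f$ and $w$, and put $h=f\sqrt w$. By the Cauchy--Schwarz inequality, $(\int h)^2\le\frac12\int h^2$. So the spectral gap in $L^2(\Lambda\backslash G)$ gives $\frac\kappa2\int h^2\le\frac14\int|\nabla h|^2$. For $u\sim v$ we have
\[
|h(u)-h(v)|\le\sqrt{w(v)}\,|f(u)-f(v)|+\eps|h(u)| .
\]
Hence $\int|\nabla h|^2\le2\int w|\nabla f|^2+2\eps^2\int h^2$, and the claim follows.
\end{proof}

\begin{corollary}\label{c:boundary}
Let $w$ be as in Lemma~\ref{l:poincare}, and let $A$ and $A'$ be periodic sets with $d(A)\le\frac12$. If every neighbor of a vertex of $A$ lies in $A\cup A'$, then $w(A)\le Cw(A')$.
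\end{corollary}

\begin{proof}
The function $|\nabla1_A|^2$ is at most $1$ and vanishes outside $N_1(A')$. Apply Lemma~\ref{l:poincare} and \eqref{e:nbhd}.
\end{proof}

\section{Partial sections}\label{s:sections}

The main results of this section are Proposition~\ref{p:halve} and Corollary~\ref{c:repair}. They say that a section of a covering which is defined on most of $X$ can be repaired, so that it is missing only near the places where the covering itself is defective. The weights are there to make the word ``near'' precise. It is essential that all constants are independent of the lattice.

Let $\Lambda$ be a lattice over $G$ and let $Y\subset V$ be $\Lambda$--invariant. Let $\widehat Y\to X[Y]$ be a covering of graphs to which the action of $\Lambda$ lifts. A \emph{partial section} is a $\Lambda$--equivariant section $s$ of this covering over $X[Z]$, for some invariant $Z\subset Y$. Its \emph{gap} is $\gap(s)=V-Z$. Thus $\gap(s)$ always contains $V-Y$.

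A vertex $v$ is \emph{$r$--interior} if $B(v,r)\subset Y$ and the covering is trivial over $X[B(v,r)]$. Let $E_r$ be the set of vertices which are not $r$--interior. If $v$ is $r$--interior, we identify all fibers over $B(v,r)$ with the set of sheets over this ball. For $u\in B(v,r)$ we then let $e(u)$ be the basis vector of $\ell^2(\text{sheets})$ given by $s(u)$, with $e(u)=0$ if $u\in\gap(s)$. Note that $e$ is constant along any path in the ball which avoids the gap.

Fix an integer $k\ge1$. For a $k$--interior vertex $v$, put
\[
\xi(v)=\sum_uP^k(v,u)\,e(u).
\]
This is a nonnegative function of total mass at most $1$ on the fiber over $v$. Define
\[
\cE(v)=\frac1D\sum_{u\sim v}\|\xi(u)-\xi(v)\|^2
\]
if $v$ is $(k+1)$--interior, and $\cE(v)=0$ otherwise.

\begin{lemma}\label{l:energy}
For every $\theta>0$ there are integers $\rho>k\ge1$ and numbers $\eps,C_\theta>0$ such that, for all $\Lambda$, $Y$, $\widehat Y$ and $s$ as above and every $\eps$--weight $w$,
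\[
\int w\,\cE\le\theta\,w(\gap(s))+C_\theta\,w(E_\rho).
\]
\end{lemma}

\begin{proof}
Choose $k$ with $2(1-\kappa)^{2k}<\theta$, and suppose that no $\rho$, $\eps$ and $C_\theta$ work. Then for each $n>k$ there is a counterexample with $\rho=n$, $\eps=1/n$ and $C_\theta=n$. We may assume that its weight is $\Lambda$--invariant. We suppress the dependence of these data on $n$, and put $m=w(\gap(s))$.

The function $\cE$ is at most $2$ and vanishes outside $N_{k+1}(\gap(s))$. So by \eqref{e:nbhd},
\[
\theta m+n\,w(E_n)<\int w\,\cE\le2^{k+2}b_{k+1}\,m .
\]
Thus $m>0$, and $w(E_n)/m\to0$ as $n\to\infty$.

For $a,b\in B(o,r)$ and $g\in G$, let $q_r(g,a,b)=\|e(ga)-e(gb)\|^2$ if $go$ is $r$--interior, and let $q_r(g,a,b)=0$ otherwise. Define
\[
\psi_{n,r}(a,b)=\frac1m\int_{\Lambda\backslash G}w(go)\,q_r(g,a,b)\,dg .
\]
This is a conditionally negative definite kernel on $B(o,r)$. Fix a path from $a$ to $b$ in this ball. Then $q_r(g,a,b)\le2$, and $q_r(g,a,b)=0$ unless the $g$--translate of the path meets the gap. By right-invariance of $dg$, every vertex $v$ satisfies
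\begin{equation}\label{e:shift}
\int_{\Lambda\backslash G}w(go)\,1_{\gap(s)}(gv)\,dg\le\big(1+\tfrac1n\big)^{\dist(o,v)}\,m .
\end{equation}
Hence $\psi_{n,r}(a,b)$ is bounded in $n$. For $r\le r'\le n$, the functions $q_r$ and $q_{r'}$ agree unless $go\in E_n$, so $\psi_{n,r}(a,b)-\psi_{n,r'}(a,b)\to0$. After passing to a subsequence, we obtain a limit $\psi(a,b)$ which does not depend on $r$. It is a conditionally negative definite kernel on $V$.

We claim that $\psi$ is $G$--invariant. Let $h\in G$ and $t=\dist(o,ho)$. If $n\ge r+t$ and $go\notin E_n$, then $q_{r+t}(g,ha,hb)=q_r(gh,a,b)$. Moreover $w(go)/w(gho)\to1$ uniformly in $g$. Using right-invariance again, we get
\[
\psi_{n,r+t}(ha,hb)=(1+o(1))\,\psi_{n,r}(a,b)+o(1),
\]
which proves the claim. Next, for $u\sim o$ we have $q_r(g,o,u)\le1_{\gap(s)}(go)+1_{\gap(s)}(gu)$. So $\psi(o,u)\le2$ by \eqref{e:shift}.

The kernel $\psi$ defines a continuous isometric action of $G$ on a Hilbert space. By Property~(T) this action has a fixed point \cite[Theorem 2.12.4]{BHV}. So there is a $U$--fixed vector $\zeta$ in a unitary representation of $G$ with
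\[
\psi(a,b)=\|\zeta(a)-\zeta(b)\|^2 .
\]
After projecting away the invariant vectors, we may assume that there are none.

For any map $f$ to a Hilbert space and real coefficients $c_a$ with sum zero,
\[
\Big\|\sum_ac_af(a)\Big\|^2=-\frac12\sum_{a,b}c_ac_b\|f(a)-f(b)\|^2 .
\]
Take $c_a=P^k(u,a)-P^k(o,a)$ with $u\sim o$. We see that $\frac1m\int w\,\cE$ is a fixed linear combination of values of $\psi_{n,k+1}$. Applying the same identity to $\zeta$ and using \eqref{e:dirichlet}, we find that it converges to
\[
4\langle(1-P)P^k\zeta,P^k\zeta\rangle\le(1-\kappa)^{2k}\cdot4\langle(1-P)\zeta,\zeta\rangle\le2(1-\kappa)^{2k}<\theta .
\]
This contradicts $\int w\,\cE>\theta m$.
\end{proof}

\begin{proposition}\label{p:halve}
There are $\eps,\delta>0$ and an integer $\rho$, depending only on $G$ and $X$, with the following property. If $s$ is a partial section with $d(\gap(s))\le\delta$, then there is a partial section $s'$ which agrees with $s$ outside $N_\rho(\gap(s))\cup E_\rho$, and such that
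\[
w(\gap(s'))\le\tfrac12\,w(\gap(s))+Cw(E_\rho)
\]
for every $\eps$--weight $w$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{l:energy} with $\theta=\frac12(128/\kappa+4D)^{-1}$. Decrease $\eps$ so that $\eps^2\le\kappa/2$, and choose $\delta$ with $b_k\delta\le\frac12$.

Let $Z'$ be the set of $(k+1)$--interior vertices $v$ with $\|\xi(v)\|^2\ge\frac34$ and $\cE(v)<\frac1{4D}$. For $v\in Z'$, exactly one point of the fiber has $\xi(v)$--mass at least $\frac34$. Call it $s'(v)$. If $u,v\in Z'$ are adjacent but $s'(u)$ and $s'(v)$ are not, then $\|\xi(u)-\xi(v)\|^2\ge\frac12$. This contradicts the bound on $\cE(v)$. So $s'$ is a partial section with domain $Z'$. If $v\notin N_\rho(\gap(s))\cup E_\rho$, then $\xi=e$ on $B(v,1)$, so $v\in Z'$ and $s'(v)=s(v)$.

Let $f=1-\|\xi\|$ on the $k$--interior vertices and $f=0$ elsewhere. Then $f$ vanishes outside $N_k(\gap(s))$, which has density at most $\frac12$. We have $|\nabla f|^2\le\cE$ outside $E_\rho$, and $|\nabla f|^2\le1$ everywhere. Also $f>\frac18$ wherever $\|\xi\|^2<\frac34$. By Lemma~\ref{l:poincare},
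\begin{align*}
w(\gap(s'))&\le w(E_\rho)+64\int wf^2+4D\int w\,\cE\\
&\le\Big(\frac{128}\kappa+4D\Big)\int w\,\cE+Cw(E_\rho).
\end{align*}
Now apply Lemma~\ref{l:energy}.
\end{proof}

From now on $\eps$ and $\rho$ are fixed, and \emph{weight} means $\eps$--weight. Proposition~\ref{p:halve} remains true if $\delta$ is decreased, and we will decrease it twice.

Consider partial sections which are each equivariant for some finite index subgroup of $\Lambda$. Call such a section \emph{large} if its gap has density at most $\delta$. Two of them \emph{agree} at $v$ if both are defined at $v$ and take the same value there. Call two large partial sections \emph{close} if they agree on a set of density at least $\frac12$.

\begin{lemma}\label{l:close}
Let $s$ and $s'$ be close, and let $A$ be the set of vertices at which they do not agree. Then
\[
w(A)\le C\big(w(\gap(s))+w(\gap(s'))\big)
\]
for every weight $w$. Hence, if $\delta$ is small enough, $d(A)\le\frac1{10}$ and closeness is an equivalence relation.
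\end{lemma}

\begin{proof}
Let $A'$ be the union of the two gaps. By uniqueness of lifts of edges, every neighbor of a vertex of $A-A'$ lies in $A$. Apply Corollary~\ref{c:boundary} to $A-A'$ and $A'$. For the last assertion take $w=1$.
\end{proof}

\begin{corollary}\label{c:repair}
Suppose that $X$ is triangle-connected. If $\delta$ is small enough, there is $\alpha_0>0$, depending only on $G$ and $X$, such that the following holds. Assume that $d(V-Y)\le\alpha_0$ and that every triangle of $X[Y]$ lifts to triangles in $\widehat Y$. Then for every $\tau>0$, every large $\Lambda$--equivariant partial section is close to a $\Lambda$--equivariant one $s'$ such that
\[
w(\gap(s'))\le Cw(V-Y)+\tau
\]
for every weight $w$.
\end{corollary}

\begin{proof}
There is $\rho'\ge\rho$ such that every loop in $X[B(v,\rho)]$ can be contracted across triangles of $X[B(v,\rho')]$. Hence $E_\rho\subset N_{\rho'}(V-Y)$, and so $w(E_\rho)\le Cw(V-Y)$. Choose $\delta$ with $b_{\rho'}\delta\le\frac12$.

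Starting from the given section $s_0$, apply Proposition~\ref{p:halve} repeatedly to get $s_1,s_2,\dots$. Taking $w=1$ shows that every $s_j$ is large if $\alpha_0$ is small, so the process continues. The sections $s_j$ and $s_{j+1}$ agree outside $N_{\rho'}(\gap(s_j))$, so they are close. Thus each $s_j$ is close to $s_0$. By induction, $w(\gap(s_j))\le2^{-j}+Cw(V-Y)$ with $C$ independent of $j$. Take $j$ large.
\end{proof}

\section{Proof of Theorem}\label{s:proof}

Most of the work lies in the case where the second factor is a tree.

\begin{proposition}\label{p:tree}
Let $G$ be a noncompact, compactly presented group with Property~{\rm(T)}, and let $X$ be a triangle-connected Cayley--Abels graph for $G$. Let $\Gamma$ be a group with a homomorphism to $G$ and an action on a locally finite tree $T$ which is not a point. Suppose that $\Gamma$ is transitive on the vertices of $X$ and on those of $T$, and that the stabilizer $\Gamma_x$ of a vertex $x$ of $T$ is a lattice over $G$. Then $\Gamma$ is finitely presented.
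\end{proposition}

We fill the triangles of $X$, and write $X\times T$ for the $2$--skeleton of the product. This complex is simply connected, and $\Gamma$ acts on it with finite stabilizers. Each cell has the form $\sigma_1\times\sigma_2$ and has at most four vertices. The constants $C$ may now also depend on the valence of $T$.

The groups $\Gamma_x$ are conjugate and pairwise commensurable. So they all define the same periodic sets and the same density $d$ on $V$, and $d$ is $\Gamma$--invariant. We identify a $\Gamma$--invariant set $Y$ of vertices of $X\times T$ with the full subcomplex that it spans. Its \emph{slice} at $x$ is $Y_x=\{v\in V\mid(v,x)\in Y\}$. We put
\[
\alpha(Y)=d(V-Y_x),
\]
which does not depend on $x$.

Call $Y$ a \emph{core} if it has finitely many $\Gamma$--orbits of vertices, $\alpha(Y)<\frac12$, and each $X[Y_x]$ is connected. Any two slices of a core meet, so a core is connected. Since $\Gamma_x$ is finitely generated, every finite set of vertices lies in a core. In particular $\Gamma$ acts properly and cocompactly on a connected complex, so it is finitely generated. By Brown's criterion \cite[Theorem 3.2]{Br}, Proposition~\ref{p:tree} will follow if every core is contained in a larger core in which all its loops are null-homotopic.

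Fix a core $Y^0$. We will prove the following, for some $\alpha_1>0$ depending on $Y^0$.

\begin{quote}
$(*)$\quad Let $Y\supset Y^0$ be connected and $\Gamma$--invariant, with $0<\alpha(Y)\le\alpha_1$. Then there is a connected $\Gamma$--invariant $Y'\supset Y^0$ with $\alpha(Y')\le\frac12\alpha(Y)$, such that every loop in $Y^0$ which is null-homotopic in $Y'$ is null-homotopic in $Y$.
\end{quote}

This is enough. Choose a core $Y^1\supset Y^0$ with $\alpha(Y^1)\le\alpha_1$, and apply $(*)$ repeatedly to obtain $Y^2,Y^3,\dots$, stopping if we reach all of $X\times T$. A loop in $Y^0$ is null-homotopic in a finite subcomplex of $X\times T$. Every orbit has positive density and $\alpha(Y^j)\to0$, so this subcomplex lies in some $Y^j$. The loop is therefore null-homotopic in $Y^{j-1}$, and eventually in $Y^1$.

So let $Y$ be as in $(*)$ and put $\alpha=\alpha(Y)$. We will choose $\alpha_1$ in the course of the proof. Let $\widetilde Y\to Y$ be the universal cover and $K$ its deck group. For each vertex $x$ of $T$, this restricts to a covering $F_x$ of $X[Y_x]$.

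For vertices $x,y$ of $T$, let $I_{xy}$ be the covering of $X[Y_x\cap Y_y]$ whose fiber over $v$ is the set of $K$--equivariant bijections $F_x(v)\to F_y(v)$. Triangles lift to triangles in $I_{xy}$. An element $\gamma\in\Gamma$ carries $I_{xy}$ to $I_{\gamma x,\gamma y}$, by conjugation with any lift of $\gamma$ to $\widetilde Y$. The choice of lift does not matter, because the bijections commute with $K$. Partial sections of $I_{xy}$ and $I_{yz}$ may be composed, on the intersection of their domains, to give a partial section of $I_{xz}$.

Let $s_{xx}$ be the identity section. For adjacent $x$ and $y$, lifting the edges from $(v,x)$ to $(v,y)$ gives a section $s_{xy}$ of $I_{xy}$ over all of $X[Y_x\cap Y_y]$. Our first step is to extend this family to all pairs.

Given such an extension and a quadruple $\by=(y_1,\dots,y_4)$ of vertices of $T$, let $\Bad(\by)$ be the set of $v\in V$ at which $s_{y_jy_l}\circ s_{y_iy_j}$ and $s_{y_iy_l}$ fail to agree, for some indices $i,j,l$. The indices may coincide, and $\Bad(\by)$ contains the gap of each $s_{y_iy_j}$.

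\begin{lemma}\label{l:identify}
If $\alpha_1$ is small enough, the family above extends to a $\Gamma$--equivariant family of partial sections $s_{xy}$ of $I_{xy}$ such that
\begin{equation}\label{e:bad}
w\big(N_1(\Bad(\by))\big)\le C\Big(\alpha^2+\sum_{i=1}^4w(V-Y_{y_i})\Big)
\end{equation}
for every quadruple $\by$ and every weight $w$.
\end{lemma}

The point is that the bound does not depend on the distances between the $y_i$.

\begin{proof}
By induction on $\dist(x,y)$ we construct $s_{xy}$ so that, for all weights $w$,
\begin{equation}\label{e:pair}
w(\gap(s_{xy}))\le C\big(w(V-Y_x)+w(V-Y_y)\big)+\alpha^2 .
\end{equation}
Here $C\ge1$ is the constant of Corollary~\ref{c:repair}. We take $\alpha_1\le\alpha_0/2$ so small that \eqref{e:pair} gives $d(\gap(s_{xy}))\le\delta/2$. Then the composite of any two of these sections is large.

The bound holds when $\dist(x,y)\le1$. Otherwise let $y'$ be the neighbor of $y$ in the direction of $x$. The group $\Gamma_x\cap\Gamma_y$ is a lattice over $G$ and fixes $y'$, so $s_{y'y}\circ s_{xy'}$ is equivariant for it. By Corollary~\ref{c:repair}, this composite is close to an equivariant partial section $s_{xy}$ which satisfies \eqref{e:pair}. We make this choice for one ordered pair in each $\Gamma$--orbit, and extend equivariantly.

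We claim that $s_{yz}\circ s_{xy}$ is close to $s_{xz}$ for all $x,y,z$. This is clear if $y=z$. Suppose that $y$ and $z$ are adjacent. If $z$ is farther from $x$ than $y$ is, the claim holds by construction. The other case follows from this one, since $s_{yz}$ is the inverse of $s_{zy}$. In general, let $z'$ be the neighbor of $z$ in the direction of $y$. By induction on $\dist(y,z)$ and Lemma~\ref{l:close}, each of the identities
\[
s_{yz}=s_{z'z}\circ s_{yz'},\qquad s_{yz'}\circ s_{xy}=s_{xz'},\qquad s_{z'z}\circ s_{xz'}=s_{xz}
\]
holds outside a set of density at most $\frac1{10}$. So $s_{yz}\circ s_{xy}$ and $s_{xz}$ agree on a set of density at least $\frac7{10}$, which proves the claim.

Now \eqref{e:bad} follows from Lemma~\ref{l:close}, \eqref{e:pair} and \eqref{e:nbhd}.
\end{proof}

We next choose the $y_i$ at random. Let $M$ be the number of cells of $X\times T$ containing a given vertex, and put $p=1/(16M)$. Let $L\ge1$ be an integer and $(v,x)$ a vertex of $X\times T$. Take vertices $x_1,\dots,x_4$ of $T$ within distance $1$ of $x$, and times $\ell_1,\dots,\ell_4\in\{0,L\}$. Run four independent lazy random walks on $T$, and let $y_i$ be the position at time $\ell_i$ of the walk started at $x_i$.

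Let $\beta(v,x)$ be the probability that $v\in N_1(\Bad(\by))$, summed over all choices of the $x_i$ and $\ell_i$. Let $\beta_L(v,x)$ be the same sum restricted to $\ell_1=\dots=\ell_4=L$. Both functions are $\Gamma$--invariant, and $\beta_L\le\beta$.

\begin{lemma}\label{l:better}
If $\alpha_1$ is small enough, there are $L$ and a connected $\Gamma$--invariant $Y'\supset Y^0$ such that:
\begin{enumerate}
\item $\beta\le p$ on $Y^0$;
\item $\beta_L\le p$ on $Y'$; and
\item $\alpha(Y')\le\alpha/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a vertex $x$ of $T$. Taking $w=1$ in \eqref{e:bad} gives $\int\beta(\cdot,x)\le C\alpha$, whatever $L$ is. The slice $Y^0_x$ consists of finitely many $\Gamma_x$--orbits, each of positive density. So (1) holds if $\alpha_1$ is small.

Consider the $\Gamma$--invariant functions $f$ on the vertices of $X\times T$, with the norm $(\int|f(\cdot,x)|^2)^{1/2}$. Let $Q$ be the operator on this $L^2$--space given by the lazy random walk in the $T$--coordinate. By mass transport for $\Gamma$, the operator $Q$ is self-adjoint and $0\le Q\le1$. A function fixed by $Q$ does not depend on the $T$--coordinate. It is then constant, since $\Gamma$ is transitive on $V$. So $Q^Lf$ converges in norm to the mean of $f$.

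Apply this to the indicator function $f$ of the complement of $Y$, and choose $L$ with $\|Q^Lf-\alpha\|\le\alpha^2$. If $y_i$ is the position at time $L$ of the walk from $x_i$, then for every weight $w$ the expected value of $w(V-Y_{y_i})$ is
\[
\int w\cdot(Q^Lf)(\cdot,x_i)\le\alpha\int w+\alpha^2 .
\]
So \eqref{e:bad} gives a constant $C_1$, independent of $Y$ and $L$, such that
\begin{equation}\label{e:mixed}
\int w\,\beta_L(\cdot,x)\le C_1\alpha\Big(\int w+\alpha\Big)
\end{equation}
for every weight $w$.

Let $A=\{v\in V\mid\beta_L(v,x)>p\}$. Given $\eta>0$, choose an integer $R$ with $C_1(1+\eps)^{-R}\le p\eta/4$. Apply \eqref{e:mixed} to the weight
\[
w(v)=(1+\eps)^{-\min(\dist(v,A),\,R)} .
\]
It equals $1$ on $A$, and $\int w\le b_R\,d(A)+(1+\eps)^{-R}$. Hence
\[
p\,d(A)\le C_1\alpha\,b_R\,d(A)+\tfrac14p\eta\alpha+C_1\alpha^2 .
\]
If $C_1\alpha_1b_R\le p/2$ and $C_1\alpha_1\le p\eta/4$, we conclude that $d(A)\le\eta\alpha$.

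By (1), the subcomplex spanned by $\{\beta_L\le p\}$ contains $Y^0$. Let $Y'$ be its component containing $Y^0$. Then $Y'$ is $\Gamma$--invariant and (2) holds. The set $V-(A\cup Y'_x)$ misses $Y^0_x$, so it has density less than $\frac12$. None of its vertices has a neighbor in $Y'_x$. By Corollary~\ref{c:boundary}, its density is at most $Cd(A)$. Thus $\alpha(Y')\le(1+C)\eta\alpha$. Choosing $\eta=\frac1{2(1+C)}$ gives (3).
\end{proof}

The last step uses the Local Lemma of Erd\H{o}s and Lov\'asz \cite{EL}. Suppose that finitely many events each have probability at most $p$, and that each is independent of the family of all but at most $n$ of the others. If $4pn\le1$, then with positive probability none of the events occurs.

\begin{lemma}\label{l:glue}
Every loop in $Y^0$ which is null-homotopic in $Y'$ is null-homotopic in $Y$.
\end{lemma}

\begin{proof}
Let $c$ be an edge loop in $Y^0$ which is null-homotopic in a finite subcomplex $\Delta$ of $Y'$. We assign to each vertex $a=(v,x)$ of $\Delta$ a vertex $y(a)$ of $T$. If $a$ lies on $c$, put $y(a)=x$. Otherwise let $y(a)$ be the position at time $L$ of a lazy random walk from $x$. These walks are taken to be independent.

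Call a cell $\sigma=\sigma_1\times\sigma_2$ of $\Delta$ \emph{good} if $s_{y(a')y(a'')}\circ s_{y(a)y(a')}$ and $s_{y(a)y(a'')}$ agree at every vertex of $\sigma_1$, for all vertices $a,a',a''$ of $\sigma$. Let $(v,x)$ be any vertex of $\sigma$. Then $\sigma_1\subset B(v,1)$, and $\sigma_2$ lies within distance $1$ of $x$. Add further independent walks if $\sigma$ has fewer than four vertices. We see that $\sigma$ fails to be good with probability at most $\beta(v,x)$, and with probability at most $\beta_L(v,x)$ if $\sigma$ has no vertex on $c$. By parts (1) and (2) of Lemma~\ref{l:better}, this probability is at most $p$ in all cases.

Whether $\sigma$ is good depends only on the values of $y$ at its vertices, and $\sigma$ shares a vertex with at most $4M$ cells. By the Local Lemma, there is an assignment $y$ for which every cell of $\Delta$ is good. Fix one.

We now build a covering of $\Delta$. Its fiber over $a=(v,x)$ is $F_{y(a)}(v)$. Consider an edge from $a=(v,x)$ to $a'=(v',x')$, so that $v'$ is equal or adjacent to $v$. To transport along this edge, first move from $v$ to $v'$ in $F_{y(a)}$, and then apply $s_{y(a)y(a')}(v')$. This is defined because the edge is good.

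For each cell $\sigma=\sigma_1\times\sigma_2$, the sections $s_{y(a)y(a')}$ identify the coverings $F_{y(a)}$, for $a$ a vertex of $\sigma$, consistently over $\sigma_1$. These coverings are trivial over the simplex $\sigma_1$. So opposite orientations of an edge give inverse maps, and transport around each $2$--cell is trivial. We therefore have a covering of $\Delta$, and transport around $c$ is trivial in it.

On $c$ we have $y(v,x)=x$. By the definition of $s_{xx'}$ for $\dist(x,x')\le1$, transport along $c$ in our covering is the same as transport in $\widetilde Y$. So $c$ lifts to a closed loop in $\widetilde Y$.
\end{proof}

Lemmas~\ref{l:better} and~\ref{l:glue} prove $(*)$, and with it Proposition~\ref{p:tree}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
If one factor is compact, then the other is discrete and is a quotient of $\Gamma$ by a finite subgroup, so there is nothing to prove. Assume that both are noncompact. If $\Gamma$ is finitely generated then $G_2$ is compactly generated. So in proving either implication we may fix Cayley--Abels graphs $X$ for $G_1$ and $X'$ for $G_2$. Since the projections are dense, $\Gamma$ is vertex-transitive on both.

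Let $T$ be the universal cover of $X'$. Let $\widetilde\Gamma$ be the group of pairs consisting of an element of $\Gamma$ and a lift to $T$ of its action on $X'$. It is an extension
\[
1\to\pi_1(X')\to\widetilde\Gamma\to\Gamma\to1 .
\]
The stabilizer in $\widetilde\Gamma$ of a vertex of $T$ maps isomorphically onto $\Lambda=\Gamma\cap(G_1\times U')$, where $U'$ is a compact open subgroup of $G_2$. This is a lattice over $G_1$.

Suppose that $G_1$ and $G_2$ are compactly presented, and take $X$ and $X'$ to be triangle-connected. By Proposition~\ref{p:tree}, $\widetilde\Gamma$ is finitely presented. There are finitely many $\Gamma$--orbits of triangles in $X'$, so $\pi_1(X')$ is the normal closure in $\widetilde\Gamma$ of a finite set. Hence $\Gamma$ is finitely presented.

Conversely, suppose that $\Gamma$ is finitely presented. Since $\Lambda$ is finitely generated, so is $\widetilde\Gamma$. Hence $\pi_1(X')$ is the normal closure in $\widetilde\Gamma$ of a finite set. So it is normally generated by loops of bounded length, and $G_2$ is compactly presented.

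It remains to treat $G_1$. Let $X_r\to X$ be the regular covering defined by the normal subgroup of $\pi_1(X)$ generated by the loops of length at most $r$. Two vertices of $X_r$ with the same image in $X$ have the same image in $X_{r'}$ for all large $r'$. Lift a finite generating set of $\Gamma$ to the universal cover of $X$. Each of the finitely many relators then acts trivially on $X_r$ for large $r$. So for some $r_0$, the action of $\Gamma$ lifts compatibly to all $X_r$ with $r\ge r_0$.

Choose a union $Z$ of finitely many $\Lambda$--orbits in $V$ with $d(V-Z)\le\delta$, and lift one vertex from each orbit to $X_{r_0}$. Vertex stabilizers in $\Lambda$ are finite, and $X[Z]$ has finitely many orbits of edges. So for large $r$, these lifts extend equivariantly to a partial section of $X_r\to X$ with domain $Z$. If also $r\ge2\rho+1$, then this covering is trivial over every ball of radius $\rho$, so $E_\rho$ is empty.

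Repeated use of Proposition~\ref{p:halve} now gives partial sections whose gaps have density tending to $0$. Any given loop in $X$ lies in the domain of one of them, and so has a closed lift. As $X_r$ is a connected regular covering, it follows that $X_r=X$. Thus $G_1$ is compactly presented.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{c:all} and~\ref{c:complex}]
Let $H_1$ and $H_2$ be the closures of the projections of the lattice $\Gamma$. Then $\Gamma$ is a lattice in $H_1\times H_2$, and $H_1\times H_2$ has finite covolume in $G_1\times G_2$ \cite[Lemma 1.6]{Ra}. So $H_1$ has finite covolume in $G_1$, and has Property~(T) \cite[Theorem 1.7.1]{BHV}. Corollary~\ref{c:all} follows from Theorem~\ref{t:main} applied to $H_1\times H_2$.

In Corollary~\ref{c:complex}, each $H_i$ acts properly and cocompactly on a simply connected complex, so it is compactly presented. The last assertion is Gandini's theorem \cite{Ga} for the $3$--dimensional complex $X_1\times X_2$.
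\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:comm}]
We may assume that $G$ is noncompact. Let $X$ be a triangle-connected Cayley--Abels graph for $G$. By density, there are elements $h_1,\dots,h_n$ of the commensurator carrying $o$ to each of its neighbors. They generate a vertex-transitive group. The HNN extension maps to $G$ by $t_i\mapsto h_i$. It acts vertex-transitively on its Bass--Serre tree, which is locally finite and has vertex stabilizer $\Lambda$. So it is finitely presented, by Proposition~\ref{p:tree}.

Finally, a finitely generated subgroup of a finitely presented group is recursively presented, and there are only countably many such groups up to isomorphism.
\end{proof}

\end{document}
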